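\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{opques}[thm]{Open Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\BHT}{\mathbf{BHT}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
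\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\cost}{cost}
\newcommand{\step}[1]{\medskip\noindent\underline{\textit{#1}}\par\nopagebreak\smallskip}

\title[Sparse bounds for the maximal bilinear Hilbert transform]
{Sparse bounds for the maximal bilinear Hilbert transform in the optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\BHT^*$ be the maximal truncation of the bilinear Hilbert transform. We show that $\BHT^*$ has a $(p_1,p_2,p_3)$ sparse bound whenever $1<p_j<\infty$ and $1/p_1+1/p_2+1/p_3<2$. The bound fails if the sum exceeds $2$, and on the boundary of the region it holds with a logarithmic bump. In particular, $\BHT^*$ maps $L^{q_1}\times L^{q_2}$ into $L^r$ in the full range $r>1/2$, and it satisfies a weak $L^{1/2}$ estimate for inputs in a class $L\log^BL$. The main tool is a trace estimate for nonnegative kernels without dense rectangles.
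\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For bounded functions $f_1,f_2$ with compact support, consider the maximal truncation of the bilinear Hilbert transform $\BHT$ and the bilinear maximal function,
\[
 \BHT^*(f_1,f_2)(x)=\sup_{\eps>0}\Big|\int_{|t|>\eps}f_1(x-t)f_2(x+t)\frac{dt}t\Big|,
 \qquad
 \mathbf M(f_1,f_2)(x)=\sup_{b>0}\frac1b\int_{-b}^b|f_1(x-t)f_2(x+t)|\,dt.
\]
For an interval $I$ and $1\le p<\infty$, put $\Phi_p(t)=\big(t\log^{23}(e+t)\big)^p$ and
\[
 \langle f\rangle_{p,I}=\Big(\frac1{|I|}\int_I|f|^p\Big)^{1/p},\qquad
 \norm f_{\Phi_p,I}=\inf\Big\{\lambda>0:\int_I\Phi_p(|f|/\lambda)\le|I|\Big\}.
\]
For $p=\infty$, both symbols stand for $\norm f_{L^\infty(I)}$. We prove the following theorem.

\begin{thm}\label{thm:main}
Let $T$ be $\BHT^*$ or $\mathbf M$, and let $f_1,f_2,f_3$ be bounded with compact support. If
\begin{equation}\label{eq:range}
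 1<p_1,p_2,p_3<\infty\qquad\text{and}\qquad\frac1{p_1}+\frac1{p_2}+\frac1{p_3}<2,
\end{equation}
then
\begin{equation}\label{eq:sparse}
 \int_\R T(f_1,f_2)|f_3|\lesssim_{p_1,p_2,p_3}\int_\R\sup_{I\ni x}\prod_{j=1}^3\langle f_j\rangle_{p_j,I}\,dx.
\end{equation}
In the closed region $1\le p_j\le\infty$, $\sum_j1/p_j\le2$, one has
\begin{equation}\label{eq:bump}
 \int_\R T(f_1,f_2)|f_3|\lesssim_{p_1,p_2,p_3}\int_\R\sup_{I\ni x}\prod_{j=1}^3\norm{f_j}_{\Phi_{p_j},I}\,dx.
\end{equation}
Both estimates fail when $\sum_j1/p_j>2$.
\end{thm}

The right side of \eqref{eq:sparse} is comparable to the supremum of $\sum_{I\in\mathcal S}|I|\prod_j\langle f_j\rangle_{p_j,I}$ over sparse families $\mathcal S$; see~\cite{Nieraeth}. So \eqref{eq:sparse} is a sparse bound in the usual sense, and it yields weighted inequalities as in~\cite{CDO,Nieraeth}. We record two unweighted consequences.

\begin{cor}\label{cor:main}
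Let $T$ be $\BHT^*$ or $\mathbf M$. If $1<q_1,q_2\le\infty$ and $1/r=1/q_1+1/q_2>0$, then
\begin{equation}\label{eq:strong}
 \norm{T(f_1,f_2)}_r\lesssim_{q_1,q_2}\norm{f_1}_{q_1}\norm{f_2}_{q_2}.
\end{equation}
Moreover, for all $\lambda_1,\lambda_2>0$,
\begin{equation}\label{eq:weak}
 |\{T(f_1,f_2)>\lambda_1\lambda_2\}|\lesssim\int_\R\Phi_1(|f_1|/\lambda_1)+\int_\R\Phi_1(|f_2|/\lambda_2).
\end{equation}
\end{cor}

By density, the principal value that defines $\BHT(f_1,f_2)$ therefore exists almost everywhere for all $f_j\in L^{q_j}(\R)$ with $1<q_j<\infty$.

Lacey and Thiele~\cite{LT97,LT99} proved \eqref{eq:strong} for $\BHT$ when $r>2/3$. The later developments closest to our result are these.

\begin{itemize}
\item Lacey~\cite{Lacey} obtained the range $r>2/3$ for $\BHT^*$ and $\mathbf M$; see also~\cite{DTT}. Zeng and Fan~\cite{ZF} proved variational estimates in that range.

\item Culiuc, Di Plinio, and Ou~\cite{CDO} proved sparse bounds for $\BHT$, and for the multipliers of~\cite{MTT}, under the condition $\sum_j1/\min(p_j,2)<2$. For the whole multiplier class, this condition cannot be relaxed beyond its boundary.

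\item Hu~\cite{Hu} and Di Plinio~\cite{DP} proved the weak-type bound for $\BHT$ at $r=2/3$.

\item Very recently, Alves and Grafakos~\cite{AGbht} and Cao, Yang, Yuan, and Zhao~\cite{CYYZ} proved \eqref{eq:strong} for $\BHT$ for all $r>1/2$. Alves and Grafakos also proved it for $\mathbf M$, by way of a distributional estimate with a logarithmic loss~\cite{AGmax}, and they study quantitative bounds that are uniform in the slopes in~\cite{AGunif}. In~\cite{AGend} they showed that $\BHT$ is not of restricted weak type $(1,1,1/2)$.
\end{itemize}

Thus the Lebesgue space bounds for $\BHT$ and $\mathbf M$ in Corollary~\ref{cor:main} are known. To the best of our knowledge, the sparse bounds outside the range of~\cite{CDO} are new even for $\BHT$, and so are the estimates for $\BHT^*$ with $r\le2/3$. Our proof does not use the results of~\cite{AGbht,AGmax,AGunif,CYYZ}.

We have not optimized the exponent $23$. By~\cite{AGend}, some bump is needed in \eqref{eq:bump} at $(1,1,\infty)$. We do not settle the following question.

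\begin{opques}
Does \eqref{eq:sparse} hold whenever $1<p_j<\infty$ and $\sum_j1/p_j=2$?
\end{opques}

Theorem~\ref{thm:main} is deduced from a model estimate, Proposition~\ref{prop:model}. It says that two inputs of height $\Delta$ with bounded averages cost only a power of $\log\Delta$. We split the spatial intervals into two families. The first involves about $\Delta^C$ scales at each point. There we write the trilinear form as the trace of a product of three kernels, and we cut two of the kernels into pieces without dense rectangles. Such pieces behave like bounded kernels under a heat flow. On the second family, the relevant frequencies equidistribute on a torus, and the form becomes an average of paraproducts. These are controlled by entropy.

\begin{rem}
Several ideas are borrowed. The heat flow of a matrix energy and the mixed trace inequality come from OpenAI's work on the triangular Hilbert transform~\cite{OAI}, which builds on~\cite{Kovac,Durcik} and is extended in~\cite{THT}. We use a different energy, unequal thresholds for the three kernels, and a bound for the energy jumps that is suited to sparse kernels. The removal of dense rectangles is modeled on~\cite{KM,AFKLM}. A selection with increasing thresholds also appears in~\cite{AGbht}, while compact groups and a reduction to intervals of bounded overlap also appear in~\cite{CYYZ}. The use of the Rademacher--Menshov argument follows~\cite{Bourgain,Lacey}.
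\end{rem}

Section~\ref{sec:prelim} introduces the local forms and the wave-packet estimate that we quote. Section~\ref{sec:model} reduces the model estimate to two propositions. The first is proved in Sections~\ref{sec:trace} and~\ref{sec:carleson}, and the second in Section~\ref{sec:good}. Section~\ref{sec:completion} finishes the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ for $a\lesssim b\lesssim a$. The constants $C,c>0$ may change from line to line.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Put $e(x)=e^{2\pi ix}$ and $\widehat f(\zeta)=\int f(x)e(-x\zeta)\,dx$. The letter $\ell$ denotes an integer power of $2$. Except in maximal functions and local norms, $I$ and $J$ are dyadic intervals. We write $c_I$ for the center of $I$ and $bI$ for its concentric dilate, and we set
\[
 \phi_s(x)=s^{-1}\phi(x/s),\qquad\phi_I(x)=\phi_{|I|}(x-c_I),\qquad[f]_I=\sup_{b\ge1}\,\langle f\rangle_{1,bI}.
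\]
A family of dyadic intervals is \emph{$N$-Carleson} if its members contained in any dyadic $J$ have total length at most $N|J|$. We use the same term for dyadic squares.

\subsection{The local forms}
We need to permute the three functions, so we work with arbitrary distinct slopes $\beta_1,\beta_2,\beta_3$. Constants may depend on them. Put
\[
 y_j=u-\beta_jt,\qquad(n_1,n_2,n_3)=(\beta_2-\beta_3,\ \beta_3-\beta_1,\ \beta_1-\beta_2).
\]
Then $\sum_jn_jy_j=0$, and any two of the $y_j$ are coordinates on the $(u,t)$-plane. The operators of Theorem~\ref{thm:main} correspond to $\beta=(1,-1,0)$.

Call a function $g$ \emph{regular} if $\|g^{(i)}\|_\infty\le C_0^{i+1}(i!)^2$ for all $i\ge0$. A regular function with support in a fixed compact set has inverse Fourier transform $O(e^{-c\sqrt{|x|}})$. Fix a large constant $K=K(\beta)$. A function $\psi$ is \emph{admissible} if $\widehat\psi$ is regular and supported in $\{K\le|\zeta|\le4K\}$. We take $C_0$ so large that the specific functions below are regular.

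Fix $\chi$ with $\widehat\chi$ regular, supported in $(-1,1)$, and $\widehat\chi(0)=1$. Then $\sum_{|I|=\ell}|I|\chi_I=1$. For admissible $\psi$, define
\begin{equation}\label{eq:form}
 \Lambda_I(f_1,f_2,f_3)=\iint f_1(y_1)f_2(y_2)f_3(y_3)\,|I|\chi_I(u)\,\psi_{|I|}(t)\,du\,dt.
\end{equation}
Its kernel satisfies
\begin{equation}\label{eq:decay}
 \big||I|\chi_I(u)\psi_{|I|}(t)\big|\lesssim|I|^{-1}\exp\Big(-c\sqrt{(|u-c_I|+|t|)/|I|}\Big).
\end{equation}

A \emph{truncation} consists of an index $j_0$ and a measurable function $\varrho:\R\to[0,\infty]$. We put $f_{j_0}^\ell=f_{j_0}\one_{\{\varrho\le\ell\}}$ and $f_j^\ell=f_j$ for $j\ne j_0$, and
\[
 \Lambda_I^\varrho(f_1,f_2,f_3)=\Lambda_I\big(f_1^{|I|},f_2^{|I|},f_3^{|I|}\big).
\]
Finally, fix an admissible $\psi^0$ such that $\sum_{k\ge0}\widehat{\psi^0}(2^k\zeta)$ agrees, for $\zeta\neq0$, with a smooth function equal to $1$ on $[-2K,2K]$.

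\begin{lem}\label{lem:avg}
Let $f_1,f_2,h\ge0$ be bounded with compact support. Put $\mathcal A_b(z)=b^{-1}\int_{|t|\le b}f_1(y_1)f_2(y_2)\,dt$, where the integral is taken on the line $y_3=z$. For every measurable $r\ge0$,
\[
 \int h(z)\sup_{b\ge r(z)}\mathcal A_b(z)\,dz\lesssim\sup_{\psi,\varrho}\sum_I|\Lambda_I^\varrho(f_1,f_2,h)|,
\]
where $\psi$ is admissible, $j_0=3$, and $\varrho\ge r$.
\end{lem}

\begin{proof}
By monotone convergence we may assume $\inf r>0$. Take $\varphi\ge0$ with $\varphi(0)>0$ and $\int\varphi=1$, such that $\widehat\varphi$ is regular and supported in $[-K,K]$. There is a measurable $\ell(z)\ge r(z)$ for which the supremum at $z$ is $\lesssim\int f_1f_2\,\varphi_{\ell(z)}(t)\,dt$. The functions $\psi^{[m]}$ with Fourier transforms $2^m(\widehat\varphi(2^{-m}\zeta)-1)\widehat{\psi^0}(\zeta)$ are admissible, and
\[
 \varphi_\ell=\sum_{\ell'\ge\ell}\psi^0_{\ell'}+\sum_{m\ge0}2^{-m}\psi^{[m]}_{2^m\ell}.
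\]
The first sum corresponds to the truncation $\varrho(z)=\ell(z)$. The $m$th term of the second sum is the difference of the truncations $2^m\ell(z)$ and $2^{m+1}\ell(z)$.
\end{proof}

Let $C_1$ be a power of $2$ such that $|y_1|,|y_2|\le1$ implies $|u|,|y_3|\le C_1-1$. Call $I$ \emph{central} if $|I|\le1$ and $I\subset[-C_1,C_1]$. If $f_1,f_2$ are supported in $[-1,1]$, then \eqref{eq:decay}, integrated in the coordinates $(y_1,y_2)$, gives
\begin{equation}\label{eq:central}
 \sum_{I\text{ not central}}|\Lambda_I^\varrho(f_1,f_2,f_3)|\lesssim\norm{f_1}_1\norm{f_2}_1\norm{f_3}_\infty.
\end{equation}

\subsection{The wave-packet estimate}
The next lemma contains everything that we use from time--frequency analysis.

\begin{lem}\label{lem:tiles}
There are constants $K_1,i_0$ with the following properties. Let $|f_j|\le1$, and fix a truncation.
\begin{enumerate}
\item[(a)] For every dyadic $J$, we have $\sum_{I\subset J}|\Lambda_I^\varrho(f_1,f_2,f_3)|\lesssim|J|$.
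\item[(b)] Suppose that the $f_j$ are supported in $[-1,1]$, that $\cI$ is a finite family of dyadic intervals, and that $0<\eta<1$. There is a finite list $\cJ$ of dyadic intervals $J$, each carrying a frequency $\xi_J$, with $\sum_{J\in\cJ}|J|\lesssim\eta^{-3}$ and the following property. Let $\cI'\subset\cI$, and for $I\in\cI'$ let $\nu_I\in L^1(\R)$ satisfy, for $0\le i\le i_0$,
\begin{equation}\label{eq:multiplier}
 \|\widehat\nu_I^{(i)}\|_\infty\lesssim|I|^i,\qquad
 |(1-\widehat\nu_I)^{(i)}(\zeta)|\lesssim\eta|I|^i\quad\text{if }I\subset J\in\cJ\text{ and }|\zeta-n_3\xi_J|\le K_1/|I|.
\end{equation}
Then
\[
 \sum_{I\in\cI'}\big|\Lambda_I\big(f_1^{|I|},f_2^{|I|},f_3^{|I|}-\nu_I*f_3^{|I|}\big)\big|\lesssim\eta^{1/2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The symbol of $\Lambda_I$ is
\begin{equation}\label{eq:symbol}
 |I|\,e\Big(c_I\sum_j\zeta_j\Big)\,\widehat\chi\Big(-|I|\sum_j\zeta_j\Big)\,\widehat\psi\Big(|I|\sum_j\beta_j\zeta_j\Big).
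\end{equation}
It is supported at distance $\simeq K/|I|$ from the line $\R(n_1,n_2,n_3)$. We apply the standard discretization~\cite{MTT,DTT}: cover the support by shifted dyadic cubes of side $\simeq1/|I|$, and expand in Fourier series. This gives a set $\mathbf S$ of tri-tiles $s=(I_s\times\omega_{s,j})_{j=1}^3$, which is a union of $O(1)$ rank one collections, such that
\[
 |\Lambda_I(g_1,g_2,g_3)|\lesssim\sum_{s:\,I_s=I}|I|\prod_{j=1}^3\sup_\phi|\langle g_j,\phi\rangle|.
\]
In the $j$th supremum, $\widehat\phi$ is supported in $\omega_{s,j}$, and the $i$th derivative of $e(c_I\zeta)\widehat\phi(\zeta)$ is bounded by $|I|^i$ for $i\le i_0$. Choose nearly extremal packets for $g_j=f_j^{|I_s|}$, and let $a_{s,j}$ be the absolute values of the resulting coefficients. The series converges for each $I$, so we may assume that $\mathbf S$ is finite and of rank one.

A tree $\mathbf T$ has a dyadic top $I_{\mathbf T}$ that contains all its intervals $I_s$. It also has a frequency $\xi_{\mathbf T}$ such that $\omega_{s,j}$ lies within $K_1/|I_s|$ of $n_j\xi_{\mathbf T}$. The quantity $\size_j$ of a collection is the supremum of $(|I_{\mathbf T}|^{-1}\sum_{s\in\mathbf T}|I_s|a_{s,j}^2)^{1/2}$ over its trees that are lacunary in coordinate $j$. For $|f_j|\le\one_{[-1,1]}$ and $i_0$ large, we quote three facts.
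\begin{itemize}
\item Every tree satisfies $\sum_{s\in\mathbf T}|I_s|a_{s,1}a_{s,2}a_{s,3}\lesssim|I_{\mathbf T}|\prod_j\size_j(\mathbf T)$.
\item $\size_j(\mathbf S)\lesssim1$.
\item From a collection with $\size_j\le\sigma\lesssim 1$, one can remove trees with $\sum|I_{\mathbf T}|\lesssim\sigma^{-5/2}$ so that the remainder has $\size_j\le\sigma/2$.
\end{itemize}
These are the tree estimate, the size estimate, and the splitting lemma of~\cite{DTT}. For the truncated index, the last one rests on the maximal Bessel inequality of~\cite{Lacey,DTT}, which gives every exponent larger than $2$ in place of $5/2$.

Apply the third fact in all coordinates at successive dyadic levels $\sigma$. For a collection $\mathbf S'$ with $\size_1(\mathbf S')\le\eta$, we obtain
\begin{equation}\label{eq:size-sum}
 \sum_{s\in\mathbf S'}|I_s|a_{s,1}a_{s,2}a_{s,3}\lesssim\sum_{\sigma\lesssim1}\sigma^{-5/2}\sigma^2\min(\sigma,\eta)\lesssim\eta^{1/2}.
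\end{equation}
Likewise, the sum over all of $\mathbf S$ is $O(1)$. By scaling, this proves (a) for the functions $f_j\one_{3J}$. The other parts contribute $\lesssim\sum_{I\subset J}|I|e^{-c\sqrt{|J|/|I|}}\lesssim|J|$ by \eqref{eq:decay}.

For (b), remove trees in the first coordinate until $\size_1\le\eta$, and let $\cJ$ list their tops. By \eqref{eq:multiplier}, the multiplier $1-\widehat\nu_I$ maps a wave packet to $O(1)$ times a wave packet. On the removed trees, the factor is $O(\eta)$. So these trees contribute $O(\eta)$, and \eqref{eq:size-sum} bounds the rest.
\end{proof}

\section{The model estimate}\label{sec:model}

In Sections~\ref{sec:model}--\ref{sec:good}, $\Delta$ exceeds a large constant, and
\[
 L=\log\Delta,\qquad D=L^3.
\]
Note that $e^{-c\sqrt D}$ decays faster than every power of $\Delta$.

\begin{defn}
A \emph{configuration} consists of functions $f_1,f_2,f_3$ supported in $[-1,1]$ and a finite family $\cI$ of dyadic intervals, such that $|f_3|\le1$ and, for $j=1,2$,
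\[
 |f_j|\le\Delta,\qquad\norm{f_j}_1\le1,\qquad[f_j]_I\le1\quad\text{for all }I\in\cI.
\]
It is \emph{central} if every $I\in\cI$ is central.
\end{defn}

\begin{prop}[Model estimate]\label{prop:model}
For every configuration, every admissible $\psi$, and every truncation,
\[
 \sum_{I\in\cI}|\Lambda_I^\varrho(f_1,f_2,f_3)|\lesssim L^{21}.
\]
\end{prop}

To a configuration we attach the $1$-Lipschitz function $r$ and the maximal function $W$ given by
\[
 r(z)=\min_{I\in\cI}\big(|I|+\dist(z,I)\big),\qquad W(z)=\sup_{b\ge r(z)}\mathcal A_b(z),
\]
where $\mathcal A_b$ is formed with $|f_1|$ and $|f_2|$. We have $W\lesssim\Delta^2\one_{[-C_1,C_1]}$. The model estimate follows from the next two propositions.

\begin{prop}\label{prop:carleson}
If the configuration is central and $\cI$ is $\Delta$-Carleson, then $\sum_{I\in\cI}|\Lambda_I(f_1,f_2,f_3)|\lesssim L^{20}$.
\end{prop}

\begin{prop}\label{prop:good}
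For every central configuration and every truncation, there is a family $\cB\subset\cI$ such that
\[
 \sum_{I\in\cB}|I|\lesssim\Delta^{70}\qquad\text{and}\qquad\sum_{I\in\cI\setminus\cB}|\Lambda_I^\varrho(f_1,f_2,f_3)|\lesssim L^2(1+\norm W_1)^{1/2}.
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:model} assuming Propositions~\ref{prop:carleson} and~\ref{prop:good}]
For fixed $\Delta$, let $U$ be the supremum of the sum to be estimated, taken over all configurations, admissible $\psi$, and truncations. It is finite by \eqref{eq:central} and Lemma~\ref{lem:tiles}(a). By \eqref{eq:central}, it is enough to consider a central configuration. Let $\cB$ be given by Proposition~\ref{prop:good}.

\step{Step I: The family $\cB$.}
For $I\in\cB$, let $g(I)$ be the largest length of a chain $I=I_1,I_2,\dots$ in $\cB$ with $|I_i|<|I_{i+1}|$ and $DI_i\cap DI_{i+1}\ne\varnothing$. Every member of such a chain satisfies $I\subset5DI_i$. Put $N=\Delta^{73}$. By Chebyshev's inequality, the intervals with $g(I)>N$ cover a set of measure $\lesssim D\Delta^{-3}$. By Lemma~\ref{lem:tiles}(a) they contribute $O(1)$, and we discard them. The remaining family, still called $\cB$, is $N$-Carleson.

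Write $|\Lambda_I^\varrho|=\int f_{j_0}\one_{\{\varrho\le|I|\}}T_I$, where $T_I$ is a unimodular multiple of the bilinear operator dual to $\Lambda_I$, applied to the other two functions. By \eqref{eq:decay}, replacing $T_I$ by $T_I\one_{DI}$ or back costs $O(1)$ in total. Among the intervals with $x\in DI$, a longer one has a smaller value of $g$. Hence
\[
 \sum_{I\in\cB}|\Lambda_I^\varrho|\lesssim1+\int|f_{j_0}|\max_{n\le N}\Big|\sum_{g(I)\le n}T_I\one_{DI}\Big|.
\]
Expand $n$ in binary. The maximum is then bounded by a sum of $O(L)$ square functions, each formed from the dyadic blocks of $\{1,\dots,N\}$ of one length. By Khintchine's inequality, the integral is
\[
 \lesssim L\Big(1+\max_\pm\int|f_{j_0}|\Big|\sum_{I\in\cB}\pm T_I\Big|\Big).
\]
The last integral is at most $\sum_{I\in\cB}|\Lambda_I|$, with $f_{j_0}$ replaced by a function of the same modulus. Proposition~\ref{prop:carleson}, with $N$ in place of $\Delta$, now gives $\sum_{I\in\cB}|\Lambda_I^\varrho|\lesssim L^{21}$.

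\step{Step II: The function $W$.}
We claim that $\norm W_1\lesssim1+D^2U$. By Lemma~\ref{lem:avg}, it suffices to bound $\sum_I|\Lambda_I^\varrho(|f_1|,|f_2|,h)|$ for $h=\one_{[-C_1,C_1]}$, $j_0=3$, and $\varrho\ge r$.

If $r(c_I)\le D|I|$, then $[f_j]_I\lesssim D$ for $j=1,2$. After a dilation by $C_1$, these intervals contribute $\lesssim D^2U$. If $r(c_I)>D|I|$, then $r\simeq r(c_I)$ on $I$, and $|y-c_I|\ge r(c_I)/2$ for every $y$ with $\varrho(y)\le|I|$. By \eqref{eq:decay} and \eqref{eq:central}, these intervals contribute
\[
 \lesssim1+\Delta^2\int_{|x|\lesssim1}\ \sum_{\ell\lesssim r(x)/D}e^{-c\sqrt{r(x)/\ell}}\,dx\lesssim1.
\]

\step{Step III: Conclusion.}
The two steps and Proposition~\ref{prop:good} give $U\lesssim L^{21}+L^2(1+D^2U)^{1/2}$. Since $U$ is finite, $U\lesssim L^{21}$.
\end{proof}

\section{A trace estimate}\label{sec:trace}

\subsection{The energy}
Let $\gamma$ be the standard Gaussian density, and let $\sigma_0,\sigma_1,\sigma_2$ be measures on $\R$ with bounded, compactly supported densities. For $z\in\R^3$ and $s>0$, put $d\mu_v=\gamma_s(x-z_v)\,d\sigma_v(x)$. Let $Z_v$ be multiplication by $(x-z_v)/s$ on $L^2(\mu_v)$. We regard bounded real kernels $F(x_0,x_1)$, $G(x_1,x_2)$, $H(x_2,x_0)$ as Hilbert--Schmidt operators, with $F:L^2(\mu_1)\to L^2(\mu_0)$ and so on cyclically. Define
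\begin{equation}\label{eq:tau}
 \tau(z,s)=\tr(Z_0FZ_1GZ_2H)=\int FGH\prod_{v=0}^2\frac{x_v-z_v}s\,d\mu_v(x_v).
\end{equation}
The function $\mathsf p(t)=t/(1+t)$ is operator monotone. Put
\[
 P_0=\mathsf p(FF^*+H^*H),\quad P_1=\mathsf p(GG^*+F^*F),\quad P_2=\mathsf p(HH^*+G^*G),\quad
 \cD=\sum_v\|P_v^{1/2}Z_vP_v^{1/2}\|_\HS^2.
\]
Finally, let $w(b)=(1+b^2)^{-2}$ and $d\pi_s(z)=w_s(z_0+z_1+z_2)\,dz$.

\begin{lem}\label{lem:energy}
There is a functional $\cE_s(F,G,H)\ge0$, with $\cE_s(0,0,0)=0$, that has the following properties.
\begin{enumerate}
\item[(a)] $-s\,\partial_s\cE_s\ge\int\cD\,d\pi_s$.
\item[(b)] $\cE_s(F,G,H)-\cE_s(F',G',H')$ is at most a constant times a sum of $O(1)$ terms
\[
 \int|\langle PV,V-V'\rangle_\HS|\,d\pi_s.
\]
Here $V$ is one of $F,G,H$ or their adjoints, and $V'$ is the corresponding primed kernel. The operator $P$ is either $\mathsf p(VV^*)$ or the $P_v$ that acts on the target space of $V$.
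\end{enumerate}
\end{lem}

\begin{proof}
For a Hilbert--Schmidt operator $R$, put $E(R)=\tr\big(RR^*-\log(1+RR^*)\big)=E(R^*)$. Let
\[
 R_0=[\,F\ \ H^*\,]:L^2(\mu_1)\oplus L^2(\mu_2)\to L^2(\mu_0),
\]
and define $R_1,R_2$ cyclically. For a large constant $C$, we take
\[
 \cE_s=\int\Big(\sum_vE(R_v)+C\big(E(F)+E(G)+E(H)\big)\Big)\,d\pi_s.
\]
The function $t^2-\log(1+t^2)$ is even and convex. So $E$ is convex, and its gradient at $R$ is $2\mathsf p(RR^*)R$. This gives (b).

We turn to (a). Each energy is a smooth function of $(z,s)$. Together with its derivatives, it is bounded by a polynomial times a sum of Gaussians, each involving two of the centers. This justifies the integrations by parts below. The Hessian of $T\mapsto\tr(T-\log(1+T))$ is the positive form
\[
 (U,U')\mapsto\tr\big((1+T)^{-1}U(1+T)^{-1}U'\big).
\]
The operator $R_0^*R_0$ is linear in $\mu_0$, and $T=R_0R_0^*=FF^*+H^*H$ is linear in the pair $(\mu_1,\mu_2)$. Also, $s\partial_{z_v}\mu_v=Z_v\mu_v$ and $s\partial_s\mu_v=s^2\partial_{z_v}^2\mu_v$. The chain rule gives
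\[
 s\partial_sE(R_0)=\sum_v\big(s^2\partial_{z_v}^2E(R_0)-J_v\big),\qquad|s^2\partial_{z_1}\partial_{z_2}E(R_0)|\le(J_1J_2)^{1/2}.
\]
Here $J_0=\tr(P_0Z_0P_0Z_0)=\|P_0^{1/2}Z_0P_0^{1/2}\|_\HS^2$ and $J_1=\tr(QZ_1QZ_1)$ with $Q=F^*(1+T)^{-1}F$, and $J_2$ is similar. Since $0\le Q\le\mathsf p(F^*F)$,
\[
 0\le J_1\le J_1^F:=\tr\big(\mathsf p(F^*F)Z_1\mathsf p(F^*F)Z_1\big).
\]
In the same way, $0\le J_2\le J_2^H:=\tr(\mathsf p(HH^*)Z_2\mathsf p(HH^*)Z_2)$.

We have $s\partial_sw_s=s^2\widetilde w_s''$ with $\widetilde w(b)=\frac12(1+b^2)^{-1}$. Both weights depend only on $z_0+z_1+z_2$, so a second derivative of either can be written as $\partial_{z_1}\partial_{z_2}$. Therefore
\begin{align*}
 s\partial_s\int E(R_0)\,d\pi_s&=\int(\widetilde w_s+3w_s)\,s^2\partial_{z_1}\partial_{z_2}E(R_0)\,dz-\int(J_0+J_1+J_2)\,d\pi_s\\
 &\le C'\int(J_1^F+J_2^H)\,d\pi_s-\int J_0\,d\pi_s.
\end{align*}
In the last step we used that $\widetilde w$ is integrable and that $J_1^F$ and $J_2^H$ each depend on only two centers.

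The energy $E(F)$ depends only on $(z_0,z_1)$. For it, the terms $\partial_{z_v}^2$ integrate to zero, and
\[
 s\partial_s\int E(F)\,d\pi_s=-\int(J_0^F+J_1^F)\,d\pi_s,
\]
where $J_0^F$ is formed with $\mathsf p(FF^*)$ and $Z_0$. Summing over the vertices and the kernels gives (a) once $C\ge C'$.
\end{proof}

\subsection{Kernels without dense rectangles}
Put $\vartheta=1/L$. Let $I_0,I_1,I_2$ be dyadic intervals of length $\ell_0$. For $\ell_1\le\ell\le\ell_0$, suppose that we are given sets $X_v^\ell\subset I_v$ and kernels $F^\ell,G^\ell,H^\ell$. For $\ell<\ell_1$, the sets are empty and the kernels are zero. We make three assumptions.
\begin{enumerate}
\item[(H1)] We have $\sigma_v(X_v^\ell\cap I)\le\ell$ whenever $|I|=\ell$. The set $X_v^{\ell/2}$ arises from $X_v^\ell$ by deleting dyadic intervals of length $\ell/2$. Also $H^\ell=H\one_{X_2^\ell\times X_0^\ell}$, where $|H|\le1$.
\item[(H2)] The kernel $F^\ell$ is supported in $X_0^\ell\times X_1^\ell$, and $0\le F^{\ell/2}\le F^\ell\lesssim\Delta$. If $X\times Y$ lies in a dyadic square of side $\ell$, then
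\[
 \ell^{-2}\int_{X\times Y}F^\ell\,d\sigma_0\,d\sigma_1\le\big(\ell^{-2}\sigma_0(X)\sigma_1(Y)\big)^{1-\vartheta}.
\]
The same holds for $G^\ell$ with $\sigma_1,\sigma_2$.
\item[(H3)] There is a $\Delta^2$-Carleson family $\cQ_F$ of dyadic squares such that $F^{\ell/2}=F^\ell$ outside its members of side $\ell$. The same holds for $G^\ell$ with a family $\cQ_G$.
\end{enumerate}
For $\ell/2<s\le\ell$, we form $\tau(z,s)$ with the kernels of index $\ell$. Let $\cT$ be the set of $(z,s)$ such that $(z_0,z_1)$ lies in a member of $\cQ_F$ of side $\ell$, where $\ell/2<s\le\ell$ and $\ell_1\le\ell\le\ell_0$.

\begin{prop}[Trace estimate]\label{prop:trace}
Under {\rm(H1)--(H3)}, we have $\displaystyle\iint_\cT|\tau|\,d\pi_s\frac{ds}s\lesssim L^2\ell_0^2$.
\end{prop}

\begin{proof}
We drop the index $\ell$ when $\ell/2\le s\le\ell$ is fixed. Norms of functions refer to $\mu_v$ restricted to $X_v^\ell$, which has mass $O(1)$ by (H1).

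\step{Step I: An improving inequality.}
Let $0\le a\le a_0$ and $0\le b\le b_0$. We claim that
\[
 \int F(x_0,x_1)a(x_0)b(x_1)\,d\mu_0\,d\mu_1\lesssim(a_0b_0)^\vartheta(\norm a_1\norm b_1)^{1-\vartheta}.
\]
On a dyadic square $I\times I'$ of side $\ell$, apply (H2) to the level sets of $a\gamma_s$ and $b\gamma_s$, and use H\"older's inequality. This bounds the integral over the square by
\[
 (a_0b_0\gamma^I\gamma^{I'})^\vartheta\Big(\int_Ia\,d\mu_0\int_{I'}b\,d\mu_1\Big)^{1-\vartheta},
\]
where $\gamma^I$ is the supremum on $I$ of $\ell$ times the Gaussian. Since $\sum_I\gamma^I\lesssim1$, another use of H\"older's inequality proves the claim.

Now $\Delta^\vartheta=e$. So for $0\le b\lesssim\Delta$, the function $Fb$ has weak $L^{1/\vartheta}$ norm $\lesssim\norm b_1^{1-\vartheta}$. As $(1/\vartheta)^\vartheta\lesssim1$, it follows that
\begin{equation}\label{eq:improving}
 \norm{Fb}_2\lesssim\norm{Fb}_{(1-\vartheta)/\vartheta}\lesssim\norm b_1^{1-\vartheta}.
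\end{equation}
The same holds for $F^*$, $G$, and $G^*$. In particular, $d=F1$ satisfies $\norm{d^{1-\vartheta}}_{1/\vartheta}\lesssim1$. The row $FF^*(x,\cdot)$ is $F$ applied to $F(x,\cdot)$, so
\begin{equation}\label{eq:rows}
 \norm{FF^*(x,\cdot)}_2\lesssim d(x)^{1-\vartheta}.
\end{equation}
Hence $F$ has operator norm $O(1)$. So do $G$ and $H$.

\step{Step II: The energy jumps.}
For $\lambda>0$, let $\cD_\lambda$ and $P_v$ be formed with the kernels $\lambda F$, $\lambda G$, $\lambda^2H$. We claim that
\begin{equation}\label{eq:dissipation}
 \int_{\ell_1/2}^{\ell_0}\int\cD_\lambda\,d\pi_s\frac{ds}s\lesssim\lambda^4\ell_0^2.
\end{equation}
By Lemma~\ref{lem:energy}(a), the left side is at most the sum over $\ell$ of the drops of $\cE_{\ell/2}$ when the index of the kernels changes from $\ell$ to $\ell/2$. We estimate the terms in Lemma~\ref{lem:energy}(b).

Consider $V=\lambda F$ and $P=P_0$. With $T=\lambda^2FF^*+\lambda^4H^*H$, the rows of $P$ are $P(x,\cdot)=(1+T)^{-1}T(x,\cdot)$. Since $\|(1+T)^{-1}\lambda^2H^*\|\le1$, the bound \eqref{eq:rows} gives
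\[
 \norm{P(x,\cdot)}_2\le\lambda^2\norm{FF^*(x,\cdot)}_2+\lambda^2\norm{H(\cdot,x)}_2\lesssim\lambda^2\big(1+d(x)^{1-\vartheta}\big).
\]
For $Q\in\cQ_F$ of side $\ell$, put $E_Q=(F^\ell-F^{\ell/2})\one_Q$. By \eqref{eq:improving} and H\"older's inequality,
\begin{align*}
 \lambda^2|\langle PF,E_Q\rangle_\HS|&\le\lambda^2\int\norm{P(x,\cdot)}_2\norm{F[E_Q(x,\cdot)]}_2\,d\mu_0(x)\\
 &\lesssim\lambda^4\int(1+d^{1-\vartheta})\norm{E_Q(x,\cdot)}_1^{1-\vartheta}\,d\mu_0(x)
 \lesssim\lambda^4\Big(\int E_Q\,d\mu_0\,d\mu_1\Big)^{1-\vartheta}.
\end{align*}
By Gaussian decay, the $\pi_s$-integral of this is $\lesssim\lambda^4|Q|^\vartheta(\int E_Q\,d\sigma_0\,d\sigma_1)^{1-\vartheta}$. We have $\sum_QE_Q=F^{\ell_0}$, whose integral is at most $\ell_0^2$. By (H3), the sum over $Q\subset I_0\times I_1$ is therefore
\[
 \lesssim\lambda^4(\Delta^2\ell_0^2)^\vartheta(\ell_0^2)^{1-\vartheta}\lesssim\lambda^4\ell_0^2.
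\]
The other terms that involve $F$, $G$, or their adjoints are handled identically. At the vertex $1$, one uses $d=F^*1+G1$.

For $H$, write $H^\ell-H^{\ell/2}=\sum_QH^\ell\one_Q$. The sum is over the dyadic squares of side $\ell/2$ that meet $X_2^\ell\times X_0^\ell$ but miss $X_2^{\ell/2}\times X_0^{\ell/2}$. These squares are pairwise disjoint, also for different $\ell$. Each contributes at most $\lambda^4\int\norm H_\HS\norm{H\one_Q}_\HS\,d\pi_s\lesssim\lambda^4|Q|$. This proves \eqref{eq:dissipation}.

\step{Step III: The trace.}
For dyadic $\lambda$, let $F_\lambda$ and $G_\lambda$ be the parts of the singular value decompositions of $F$ and $G$ with singular values at most $\lambda^{-1}$. Let $H_\lambda$ be the part of $H$ with singular values at most $\lambda^{-2}$. Let $\tau_\lambda$ be the corresponding trace. By Step~I, $\tau=\tau_{\lambda_0}$ for some $\lambda_0\simeq1$.

The difference $\tau_\lambda-\tau_{2\lambda}$ is a sum of three traces. In each of them, one kernel is a difference such as $G_\lambda-G_{2\lambda}$, and the other two have index $\lambda$ or $2\lambda$. We treat
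\[
 \tr\big(Z_0F_{2\lambda}Z_1(G_\lambda-G_{2\lambda})Z_2H_\lambda\big);
\]
the other two are alike. By operator monotonicity, $F_{2\lambda}^*F_{2\lambda}\lesssim\lambda^{-2}P_1$ and $H_\lambda H_\lambda^*\lesssim\lambda^{-4}P_2$. The projections onto the ranges of $G_\lambda-G_{2\lambda}$ and of its adjoint are $\lesssim P_1$ and $\lesssim P_2$. Thus there are operators $U_i$ of norm $O(1)$ with
\[
 F_{2\lambda}=\lambda^{-1}U_1P_1^{1/2},\qquad G_\lambda-G_{2\lambda}=\lambda^{-1}P_1^{1/2}U_2P_2^{1/2},\qquad H_\lambda=\lambda^{-2}P_2^{1/2}U_3.
\]
Split $Z_0$ at height $L$. The bounded part contributes $\lesssim L\lambda^{-4}\cD_\lambda$, by the Cauchy--Schwarz inequality for the two factors $P_v^{1/2}Z_vP_v^{1/2}$. The other part contributes at most
\[
 \norm{Z_0\one_{\{|Z_0|>L\}}F}_\HS\norm{Z_1G}_\HS\norm{Z_2H}_\HS\lesssim\Delta^2e^{-cL^2}\omega,
\]
where $\omega=\exp\big(-c\dist((z_0,z_1),I_0\times I_1)^2/\ell^2\big)$.

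We stop at $\lambda_1\simeq\Delta^5$. Since $\|Z_2H_\lambda\|^2\le\|H_\lambda\|\norm{Z_2^2H}_\HS\lesssim\lambda^{-2}$, we have $|\tau_{\lambda_1}|\lesssim\Delta^2\lambda_1^{-1}\omega$. Altogether,
\[
 |\tau|\lesssim L\sum_{\lambda_0\le\lambda<\lambda_1}\lambda^{-4}\cD_\lambda+\Delta^{-3}\omega.
\]
The sum has $O(L)$ terms, and $\iint_\cT\omega\,d\pi_s\,ds/s\lesssim\Delta^2\ell_0^2$ by (H3). The proposition now follows from \eqref{eq:dissipation}.
\end{proof}

\section{The estimate for Carleson families}\label{sec:carleson}

\subsection{Decomposition into atoms}
Fix a smallest scale $\ell_1$ and a number $0<\vartheta\le1/2$.

\begin{defn}
A \emph{$\vartheta$-atom} consists of a dyadic square $S=I\times I'$, positive numbers $\Pi,m,m'$, and, for $\ell_1\le\ell\le|I|$, sets $X^\ell\subset I$, $Y^\ell\subset I'$ and kernels $V^\ell\ge0$ supported in $X^\ell\times Y^\ell$, such that:
\begin{enumerate}
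\item[(i)] $V^{\ell/2}\le V^\ell$, and $X^{\ell/2},Y^{\ell/2}$ arise from $X^\ell,Y^\ell$ by deleting dyadic intervals of length $\ell/2$;
\item[(ii)] $|X^\ell\cap J|\le m\ell$ and $|Y^\ell\cap J|\le m'\ell$ whenever $|J|=\ell$;
\item[(iii)] $\ell^{-2}\int_{X\times Y}V^\ell\le\Pi(\ell^{-2}|X||Y|)^{1-\vartheta}$ whenever $X\times Y$ lies in a dyadic square of side $\ell$.
\end{enumerate}
We put $V^\ell=0$ for $\ell>|I|$. The \emph{cost} of the atom is $\Pi(mm')^{1-\vartheta}|S|$.
\end{defn}

\begin{lem}\label{lem:atoms}
Let $S_*=I_*\times I_*'$ be a dyadic square, and let $X_*\subset I_*$ satisfy $|X_*|\le m_*|I_*|$, where $0<m_*\le2$. Let $0\le V\le\Delta$ be supported in $X_*\times I_*'$. Then there are finitely many $\vartheta$-atoms in $S_*$ whose kernels of index $\ell$ add up to $V$ for each $\ell_1\le\ell\le|I_*|$. Each of them satisfies
\[
 \Pi\ge m_*^\vartheta,\qquad\tfrac12\Delta^{-1/\vartheta}m_*\le m,m'\le2,
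\]
and their total cost is $\lesssim\vartheta^{-2}\big(m_*|S_*|+\log(\Delta m_*^{-\vartheta})\int V\big)$.
\end{lem}

\begin{proof}
We first cut $V$ into \emph{pieces}, which are restrictions of $V$ to disjoint sets. Each piece has a top square, a rectangle, two densities, and a label. We start with the single piece $V$. Its top is $S_*$, its rectangle is $X_*\times I_*'$, its densities are $(m_*,1)$, and its label is $m_*^\vartheta$.

Go through the scales $\ell$ in decreasing order. Suppose that a piece $V_0$ has label $\Pi_0$, and that some $X\times Y$ in a dyadic square $Q$ of side $\ell$ satisfies
\begin{equation}\label{eq:dense}
 \ell^{-2}\int_{X\times Y}V_0>2\Pi_0(mm')^{1-\vartheta},\qquad m=|X|/\ell,\quad m'=|Y|/\ell.
\end{equation}
Then we remove $V_0\one_{X\times Y}$ from $V_0$ and make it a new piece. Its top is $Q$, its rectangle is $X\times Y$, its densities are $(m,m')$, and its label is $2\Pi_0$. We repeat this, also for new pieces, until \eqref{eq:dense} no longer occurs at scale $\ell$. Let $V_0^\ell$ be the state of a piece at that moment.

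From \eqref{eq:dense} and $V\le\Delta$ we get $2\Pi_0<\Delta(mm')^\vartheta$. So $mm'\ge\Delta^{-1/\vartheta}m_*$, and all labels are at most $\Delta$. Each point is therefore moved at most $\log_2(\Delta m_*^{-\vartheta})$ times. The mass of a new piece is bounded below, so the procedure ends. Define the cost of a piece as for an atom, with the label in place of $\Pi$. By \eqref{eq:dense}, the cost of a new piece is at most its initial mass. Hence the total cost of the pieces is at most $m_*|S_*|+\log_2(\Delta m_*^{-\vartheta})\int V$. Every piece satisfies (iii) with $\Pi$ equal to twice its label.

It remains to arrange (ii). Consider a piece with top $I\times I'$, rectangle $X\times Y$, and densities $(m,m')$. For dyadic $J\subset I$, let $m(J)$ be the least number $2^im$, $i\ge0$, that bounds the density of $X$ in all dyadic intervals between $J$ and $I$. Define $m'(J')$ in the same way. For each pair of values $(2^im,2^{i'}m')$, take the maximal dyadic squares $J\times J'$ of side at least $\ell_1$ on which $(m(J),m'(J'))$ equals that pair. Each of them is the top of an atom with these two densities. Its set $X^\ell$ is the part of $X$ in those intervals $J_1\subset J$ of length $\ell$ for which $m(J_1)=m(J)$. Its set $Y^\ell$ is defined likewise, and its kernel is $V_0^\ell\one_{X^\ell\times Y^\ell}$. The kernels of these atoms add up to $V_0^\ell$.

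By the weak $(1,1)$ inequality, the tops that belong to the pair $(i,i')$ have total area at most $4\cdot2^{-i-i'}|I||I'|$. So the atoms cost $\lesssim\sum_{i,i'}2^{-(i+i')\vartheta}\lesssim\vartheta^{-2}$ times as much as the piece.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:carleson}}
By linearity we may assume $f_j\ge0$. Let $\ell_1$ be the smallest length in $\cI$. Note that $\sum_{I\in\cI}|I|\lesssim\Delta$.

\step{Step I: Passage to a trace.}
For $x\in\R^3$, put $t(x)=x_0+x_1+x_2$ and $u(x)=\beta_2x_0+\beta_3x_1+\beta_1x_2$. Then $y_1,y_2,y_3$ do not depend on $x_2,x_0,x_1$, respectively. Define
\[
 F(x_0,x_1)=f_1(y_1)\one_{[0,1)}(x_1),\qquad G(x_1,x_2)=f_2(y_2)\one_{[0,1)}(x_1),\qquad H(x_2,x_0)=f_3(y_3).
\]
We have $\Lambda_I=|n_3|\int_{\R^3}FGH\,|I|\chi_I(u)\psi_{|I|}(t)\,dx$. The kernel $F$ is supported in $O(1)$ unit dyadic squares, and we may assume that it is supported in one.

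The function $\chi_I(u(x))\psi_{|I|}(t(x))$ is a superposition of characters of $\R^3$ whose three frequencies all have size $\simeq K/|I|$. We may therefore divide its Fourier transform by that of $\prod_v(x_v/s)\gamma_s(x_v)$. For $|I|/2<s\le|I|$, this gives
\[
 \Lambda_I=\int_{\R^3}h_{I,s}(z)\,\tau(z,s)\,dz,\qquad|h_{I,s}(z)|\lesssim|I|^{-1}\exp\Big(-c\sqrt{(|u(z)-c_I|+|t(z)|)/|I|}\Big),
\]
where $\tau$ is the integral in \eqref{eq:tau} with Lebesgue measure in place of each $\sigma_v$.

Let $\cT_0$ be the set of $(z,s)$ such that $|I|/2<s\le|I|$ and $|u(z)-c_I|+|t(z)|\le D|I|$ for some $I\in\cI$. We have $|\tau|\lesssim\Delta^2e^{-cz_1^2}$ and $\sum_{|I|=\ell}|h_{I,s}(z)|\lesssim w_s(t(z))$. Averaging in $s$, we obtain
\begin{equation}\label{eq:to-trace}
 \sum_{I\in\cI}|\Lambda_I|\lesssim1+\iint_{\cT_0}|\tau|\,d\pi_s\frac{ds}s.
\end{equation}

Let $\cQ_F$ consist of the dyadic squares $Q$ in the $(x_0,x_1)$-plane for which there is an $I\in\cI$, with $|I|$ equal to the side of $Q$, such that $|y_1-c_I|\le CD|I|$ somewhere on $Q$. Define $\cQ_G$ in the $(x_1,x_2)$-plane with $y_2$. Consider a dyadic square of side $\ell_0$. One interval $I$ accounts for area $\lesssim D|I|\ell_0$ in it, and the relevant intervals lie in an interval of length $\lesssim D\ell_0$. So both families are $CD^2\Delta$-Carleson, and hence $\Delta^2$-Carleson.

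Call $x$ \emph{active at scale $\ell$} if $|t(x)|\le4D\ell$ and the points $(x_0,x_1)$ and $(x_1,x_2)$ lie in members of $\cQ_F$ and $\cQ_G$ of side $\ell$. If $(z,s)\in\cT_0$ and $\ell/2<s\le\ell$, then every $x$ with $\max_v|x_v-z_v|\le D\ell$ is active at scale $\ell$. By Gaussian decay, we may thus multiply $FGH$ at scale $\ell$ by any function with values in $[0,1]$ that equals $1$ at the active points. This changes \eqref{eq:to-trace} by $O(1)$.

\step{Step II: Two decompositions.}
Put $\vartheta=1/L$ and $\vartheta_1=1/L^2$. Apply Lemma~\ref{lem:atoms} to $F$, with $\vartheta_1$ and $m_*=1$. This gives atoms $a$ with kernels $F_a^\ell$, and
\begin{equation}\label{eq:cost-a}
 \sum_a\cost(a)\lesssim L^5,\qquad m_a'\ge\tfrac12\Delta^{-1/\vartheta_1}.
\end{equation}
We keep only the atoms whose top $S_a=I_0\times I_1$ contains a member of $\cQ_F$. Fix one, and let $Y_a=Y_a^{|I_1|}$.

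There are $O(D)$ dyadic intervals $I_2$ of length $|I_1|$ within distance $4D|I_1|$ of $-I_0-I_1$. Fix one of them. On $I_1\times I_2$, the variable $y_2$ stays within $CD|I_1|$ of some $I\in\cI$ with $|I|\le|I_1|$. Since $[f_2]_I\le1$,
\[
 \int_{Y_a\times I_2}G\lesssim D\,m_a'|S_a|.
\]
Apply Lemma~\ref{lem:atoms} to $G\one_{Y_a\times I_2}$, with $\vartheta$ and $m_*=m_a'$. By \eqref{eq:cost-a}, $\log(\Delta m_*^{-\vartheta})\lesssim L^2$. We obtain atoms $b$ with kernels $G_b^\ell$, and
\begin{equation}\label{eq:cost-b}
 \sum_b\cost(b)\lesssim L^4D\,m_a'|S_a|,\qquad m_b\ge\tfrac12\Delta^{-1/\vartheta}m_a',\qquad\Pi_b\ge(m_a')^\vartheta.
\end{equation}
For an atom $b$ with top $S_b=I_1'\times I_2'$, there are $O(D)$ dyadic intervals $I_0'\subset I_0$ of length $|I_1'|$ within distance $4D|I_1'|$ of $-I_1'-I_2'$.

To each choice of $(a,I_2,b,I_0')$ and each $\ell\le|I_1'|$, we attach the sets
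\[
 X_0^\ell=X_a^\ell\cap I_0',\qquad X_1^\ell=Y_a^\ell\cap X_b^\ell,\qquad X_2^\ell=Y_b^\ell,
\]
and the restrictions of $F_a^\ell$, $G_b^\ell$, and $H$ to the products of these sets. We modify the first kernel as follows. At a given point, replace its value at scale $\ell$ by its value at scale $\ell'$, where $\ell'\le\ell$ is the largest side of a member of $\cQ_F$ that contains the point. If there is no such member, replace it by $0$. Modify the second kernel in the same way with $\cQ_G$. The kernels only decrease, they do not change at active points, and now (H3) holds.

At each scale, the products of the three kernels, summed over all choices, give $FGH$ times a function with values in $[0,1]$. This function equals $1$ at the active points. By Step~I, it suffices to add up the contributions of all choices to \eqref{eq:to-trace}.

\step{Step III: Summation.}
Fix one choice. Put $m_0=m_a$, $m_1=\min(m_a',m_b)$, $m_2=m_b'$, and let $\sigma_v$ be $m_v^{-1}$ times Lebesgue measure on $I_v'$. Then (H1) holds. Divide the first two kernels by
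\[
 \alpha=\Pi_a(m_0m_1)^{-\vartheta_1}\qquad\text{and}\qquad\alpha'=\Pi_b(m_1m_2)^{-\vartheta}.
\]
Both numbers are $\gtrsim1$. Property (iii) of the atoms gives (H2), because $\vartheta_1\le\vartheta$ and the quantity in parentheses in (H2) may be assumed to be at most $1$. By Proposition~\ref{prop:trace}, the contribution of this choice is
\[
 \lesssim L^2\alpha\alpha'm_0m_1m_2|S_b|\le L^2\,\Pi_a\,m_a^{1-\vartheta_1}m_1^{-\vartheta_1}\cost(b).
\]
Since $\Delta^{\vartheta_1/\vartheta}=e$, the second bound in \eqref{eq:cost-b} shows that $m_1^{-\vartheta_1}\lesssim(m_a')^{-\vartheta_1}$. Summing over $I_0'$, $b$, and $I_2$, we get $\lesssim L^6D^3\cost(a)$. By \eqref{eq:cost-a}, the total is $\lesssim L^{11}D^3=L^{20}$. \qed

\section{The estimate for the remaining intervals}\label{sec:good}

In this section we prove Proposition~\ref{prop:good}. We may assume $f_j\ge0$. Apply Lemma~\ref{lem:tiles}(b) to $f_1/\Delta$, $f_2/\Delta$, $f_3$ with $\eta=\Delta^{-4}$. We obtain a list $\cJ$ with $\sum_{J\in\cJ}|J|\lesssim\Delta^{12}$. Put $\cJ_I=\{J\in\cJ:J\supset I\}$ and $d=\Delta^{14}$. The intervals with $\#\cJ_I>d$ cover a set of measure $\lesssim\Delta^{-2}$, so they contribute $O(1)$ by Lemma~\ref{lem:tiles}(a). From now on, $\#\cJ_I\le d$.

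\subsection{Good intervals}
Let $R=\lceil\eta^{-2}\rceil$ and $\Omega=(3R/\eta)^{2d}$. For $m\in\Z^{\cJ_I}$, write $m\cdot\xi=\sum_Jm_J\xi_J$. Put
\[
 \kappa_I=\max_{|m_J|\le R}\min\Big(|I||m\cdot\xi|,\ \frac1{|I||m\cdot\xi|}\Big).
\]
Let $\rho_I|I|$ be the distance from $c_I$ to the nearest endpoint of an interval $J\in\cJ$ with $|J|\ge|I|$, with $\rho_I=\infty$ if there is none. Set $\eps_I=\Omega\kappa_I+\rho_I^{-2}$. We call $I$ \emph{good} if $\eps_I\le\Delta^{-100}$, and we let $\cB$ consist of the other intervals.

\begin{lem}\label{lem:count}
We have $\sum_{I\in\cB}|I|\lesssim\Delta^{70}$ and $\sum_{I\text{ good}}|I|\eps_I\lesssim\Delta^{-10}$.
\end{lem}

\begin{proof}
Fix $\cJ_I$. Suppose that $n$ of the numbers $m\cdot\xi$ are positive and increase by factors of at least $2$. Their $2^n$ subset sums are distinct, so $2^n\le(2nR+1)^d$. Hence the nonzero numbers $|m\cdot\xi|$ lie in $O(dL)$ dyadic ranges. Along the intervals that contain a given point $x$, the set $\cJ_I$ takes at most $d+1$ values. So for $0<\delta<1/2$, there are $O(d^2L\log(1/\delta))$ intervals $I\ni x$ with $\kappa_I>\delta$. The sum of $\kappa_I$ over the other intervals $I\ni x$ is $O(d^2L\delta)$. We use this with $\delta\simeq\Delta^{-100}/\Omega$, noting that $\log\Omega\lesssim dL$, and integrate over $x\in[-C_1,C_1]$.

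Next, for $M\ge1$,
\[
 \sum_{\rho_I\le M}|I|\lesssim M\sum_{J\in\cJ}|J|,\qquad\sum_{\rho_I\ge M}|I|\rho_I^{-2}\lesssim M^{-1}\sum_{J\in\cJ}|J|.
\]
Taking $M\simeq\Delta^{50}$ finishes the proof.
\end{proof}

Let $k$ be $\eta$ plus $1-\eta$ times the Fej\'er kernel of degree $R$ on $\T=\R/\Z$. Put $k_1=k_2=k$ and $k_3=k*k$. Then $k_j\ge\eta$, $\int k_j=1$, and $\int k_j(\theta)|e(\theta)-1|\,d\theta\lesssim\eta$. Let $(a_1,a_2,a_3)=(n_1,n_2,-n_3)$, so that $a_3y_3=a_1y_1+a_2y_2$. For a good interval $I$ and $\theta\in\T^\cJ$, define
\[
 \Gamma_j(x,\theta)=\prod_{J\in\cJ_I}k_j(a_j\xi_Jx-\theta_J).
\]
We suppress the dependence on $I$. Let $w_j(\theta)$ be the sum of those terms in the Fourier series of $\Gamma_j(c_I,\cdot)$ whose index $m$ satisfies $|I||m\cdot\xi|\le1$. With convolution on $\T^\cJ$, we have
\begin{equation}\label{eq:conv}
 \Gamma_1(y_1,\cdot)*\Gamma_2(y_2,\cdot)=\Gamma_3(y_3,\cdot),\qquad w_1*w_2=w_3.
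\end{equation}

Suppose that $|\omega(x)|+|\omega'(x)|\lesssim(1+|x|)^{-3}$. Each index $m$ satisfies $|I||m\cdot\xi|\le\kappa_I$ or $|I||m\cdot\xi|\ge1/\kappa_I$. Integrating term by term, we find
\[
 \int\omega_I(x)\Gamma_j(x,\theta)\,dx=w_j(\theta)\int\omega+O\big((3R)^d\kappa_I\big).
\]
Since $\Gamma_j\ge\eta^d$, this implies $w_j\ge\eta^d/2$, and then
\begin{equation}\label{eq:equi}
 \int\omega_I(x)\Gamma_j(x,\theta)\,dx=w_j(\theta)\Big(\int\omega+O(\eps_I)\Big).
\end{equation}
The definition of $w_3$ also gives
\begin{equation}\label{eq:invariant}
 \Big|\frac1{w_3(\theta+a_3b\xi)}-\frac1{w_3(\theta)}\Big|\lesssim(3R)^{-d}\,\eps_I\frac{|b|}{|I|},\qquad b\in\R.
\end{equation}

\subsection{Reduction to paraproducts}
Fix a Schwartz function $\upsilon$ such that $\widehat\upsilon$ has compact support and equals $1$ near $[-K_1,K_1]$. For a good interval $I$ of length $\ell$, put
\[
 \cK(z,z')=\int\frac{\Gamma_3(z,\theta)\Gamma_3(z',\theta)}{w_3(\theta)}\,d\theta,\qquad\nu_I(b)=\upsilon_\ell(b)\,\cK(c_I,c_I-b).
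\]

\begin{lem}\label{lem:nu}
The functions $\nu_I$ satisfy \eqref{eq:multiplier}.
\end{lem}

\begin{proof}
For $\omega$ as above, \eqref{eq:equi} gives
\begin{equation}\label{eq:K-equi}
 \int\omega_\ell(b)\cK(c_I,c_I-b)\,db=\int\omega+O(\eps_I).
\end{equation}
Since $\cK\ge0$, it follows that $\int|b/\ell|^i|\nu_I(b)|\,db\lesssim_i1$. This is the first bound in \eqref{eq:multiplier}.

Let $J\in\cJ_I$ and $\omega(x)=(1+x^2)^{-2}$. We claim that
\begin{equation}\label{eq:almost-period}
 \int\omega_\ell(b)\,|e(a_3\xi_Jb)-1|\,\cK(c_I,c_I-b)\,db\lesssim\eta.
\end{equation}
Insert the definition of $\cK$, and bound $|e(a_3\xi_Jb)-1|$ by
\[
 |e(a_3\xi_Jc_I-\theta_J)-1|+|e(a_3\xi_J(c_I-b)-\theta_J)-1|.
\]
For the first term, integrate in $b$ with \eqref{eq:equi}. The result is $\lesssim\int k_3(\theta)|e(\theta)-1|\,d\theta\lesssim\eta$. The substitution $\theta\mapsto\theta-a_3b\xi$ turns the second term into the first, up to an error $O(\eps_I)$ by \eqref{eq:invariant}. This proves the claim.

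Now let $|\zeta|\le K_1/\ell$. We have
\[
 \widehat\nu_I^{(i)}(n_3\xi_J+\zeta)=\int(-2\pi\sqrt{-1}\,b)^i\,\upsilon_\ell(b)e(-\zeta b)\,e(a_3\xi_Jb)\,\cK(c_I,c_I-b)\,db.
\]
By \eqref{eq:almost-period} and \eqref{eq:K-equi}, this equals $\ell^i\widehat\upsilon^{(i)}(\ell\zeta)+O(\eta\ell^i)$. This is the second bound.
\end{proof}

By Lemma~\ref{lem:tiles}(b) and $\Delta^2\eta^{1/2}=1$, we may replace $f_3^\ell$ by $\nu_I*f_3^\ell$ on all good intervals, at a total cost $O(1)$. By \eqref{eq:invariant},
\[
 \cK(c_I,c_I-b)=\cK(z,z-b)+O(\eps_I|z-c_I|/\ell).
\]
Put $g_j^\theta=f_j^\ell\,\Gamma_j(\cdot,\theta)$. Using \eqref{eq:conv}, we obtain
\begin{equation}\label{eq:average}
 \Lambda_I(f_1^\ell,f_2^\ell,\nu_I*f_3^\ell)=\iint\frac{\Lambda_I\big(g_1^{\theta'},g_2^{\theta''},\upsilon_\ell*g_3^{\theta'+\theta''}\big)}{w_3(\theta'+\theta'')}\,d\theta'\,d\theta''+O(\Delta^2\eps_I|I|).
\end{equation}
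The errors add up to $O(1)$ by Lemma~\ref{lem:count}.

Multiply the symbol \eqref{eq:symbol} by $\widehat\upsilon(\ell\zeta_3)$. On the support of the product, all three frequencies satisfy $\ell|\zeta_j|<K_2$ for a constant $K_2$. Because $K$ is large, at least two of them satisfy $\ell|\zeta_j|\ge1$. Define
\[
 \delta_j(\theta)=\sup_\phi\Big|\int g_j^\theta\,\phi_I\Big|,
\]
where $\widehat\phi$ is supported in $\{1/2\le|\zeta|\le2K_2\}$ and $\|\widehat\phi\|_{C^{30}}\le1$. For $j=1,2$, define also
\[
 \bar g_j(\theta)=\frac1\ell\int(1+f_j(x))\,\Gamma_j(x,\theta)\Big(1+\frac{|x-c_I|}\ell\Big)^{-11}dx.
\]
By \eqref{eq:equi} and $[f_j]_I\le1$,
\begin{equation}\label{eq:trivial}
 \delta_j\lesssim\bar g_j,\quad w_j\lesssim\bar g_j\lesssim\Delta w_j,\quad\int\bar g_j\,d\theta\lesssim1\quad(j=1,2),\qquad\delta_3\lesssim w_3.
\end{equation}
A partition of unity and a Fourier series expansion of the symbol bound the main term of \eqref{eq:average} by a constant times
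\begin{equation}\label{eq:paraproduct}
 |I|\iint\Big(\delta_1(\theta')\delta_2(\theta'')+\big(\delta_1(\theta')\bar g_2(\theta'')+\bar g_1(\theta')\delta_2(\theta'')\big)\frac{\delta_3}{w_3}(\theta'+\theta'')\Big)\,d\theta'\,d\theta''.
\end{equation}

\subsection{Two square function estimates}

\begin{lem}\label{lem:square}
We have
\begin{align}
 \sum_{I\text{ good}}|I|\int\frac{\delta_j^2}{\bar g_j}\,d\theta&\lesssim L\qquad(j=1,2),\label{eq:sq1}\\
 \sum_{I\text{ good}}|I|\int\frac{\delta_3^2}{w_3^2}\,(\bar g_1*\bar g_2)\,d\theta&\lesssim L^2(1+\norm W_1).\label{eq:sq2}
\end{align}
\end{lem}

\begin{proof}
Fix $j$. We compare $\delta_j$ with the differences of a martingale.

\step{Step I: The filtration.}
Let $a=5$ if $j\le2$, and $a=4$ if $j=3$. Let $q$ be the density of a centered Gaussian whose variance $T\ge1$ is random, with $\mathbb P(T>t)=t^{-a}$. Let $p$ be the density of $\sum_{i\ge1}2^{-i}N_i$, where the $N_i$ are independent with density $q$. Then $p$ is a Gaussian mixture whose variance is at least $1/3$ and has tail $\simeq t^{-a}$. Therefore
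\[
 p(x)\simeq q(x)\simeq(1+|x|)^{-2a-1},\qquad p_{2\ell}=p_\ell*q_\ell,
\]
and $\widehat p$ is positive and smooth away from $0$.

Let $X$ be distributed according to Lebesgue measure on $\R$. We write $\E$ for the integral on the resulting $\sigma$-finite space. Put $Y_\ell=X+\sum_{\ell'<\ell}\ell'N_{\ell'}$, with independent variables $N_{\ell'}$ of density $q$. For $J\in\cJ$, let $\Theta_J\in\T$ be $a_j\xi_JX$ plus an independent noise of density $k_j$ if $X\in J$. If $X\notin J$, let $\Theta_J$ be uniform and independent. Let $\cF_\ell$ be generated by the $Y_{\ell'}$ with $\ell'\ge\ell$ and the $\Theta_J$ with $|J|\ge\ell$. Define $\cF_\ell'$ in the same way, but omit $Y_\ell$. Then $\cF_\ell\supset\cF_\ell'\supset\cF_{2\ell}$. Put
\[
 u_\ell=\E[f_j^\ell(X)\mid\cF_\ell],\qquad u_\ell'=\E[f_j^\ell(X)\mid\cF_\ell'],\qquad d_\ell=u_\ell-u_\ell'.
\]
Only the finitely many scales between the smallest length in $\cI$ and $1$ are needed.

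\step{Step II: Martingale estimates.}
Let $j\le2$ and $\Psi(t)=(1+t)\log(1+t)-t$. By Taylor's formula and Jensen's inequality,
\[
 \frac12\,\E\frac{d_\ell^2}{1+u_\ell+u_\ell'}\le\E\Psi(u_\ell)-\E\Psi(u_\ell'),\qquad
 \E\Psi(u_\ell)\le\E\Psi(u_{\ell/2}')+\log(1+\Delta)\,\|f_j^\ell-f_j^{\ell/2}\|_1.
\]
The functions $f_j^\ell$ are monotone in $\ell$, so the sum telescopes to
\begin{equation}\label{eq:entropy}
 \sum_\ell\E\frac{d_\ell^2}{1+u_\ell+u_\ell'}\lesssim L.
\end{equation}

Let $j=3$ and $S=\sum_\ell d_\ell^2$. The same argument with $\Psi(t)=t^2$ gives $\E S\lesssim1$. Applied conditionally, it gives $\E[\sum_{\ell'\le\ell}d_{\ell'}^2\mid\cF_\ell]\lesssim1$. Expanding $S^n$ and conditioning $n-1$ times, we get $\E S^n\le n!\,C^n$. Take $n=\lceil L\rceil$. By H\"older's and Doob's inequalities, and since $W\lesssim\Delta^2$,
\begin{equation}\label{eq:weighted}
 \sum_\ell\E\big(d_\ell^2\,\E[1+W(X)\mid\cF_\ell']\big)\lesssim1+n^2\norm W_{n/(n-1)}\lesssim L^2(1+\norm W_1).
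\end{equation}

\step{Step III: Comparison with $\delta_j$.}
Let $I$ be good, with $|I|=\ell$. Put
\[
 \Gamma^\ell(x,\theta)=\prod_{J\ni x,\ |J|\ge\ell}k_j(a_j\xi_Jx-\theta_J),\qquad v(z,\theta)=\int p_\ell(z-x)\Gamma^\ell(x,\theta)\,dx.
\]
The variables $Y_\ell$, $Y_{2\ell}$, $(\Theta_J)_{|J|\ge\ell}$ have joint density $v(z,\theta)q_\ell(z'-z)$. Here $u_\ell$ is a function of $(z,\theta)$, and $u_\ell'$ is a function of $(z',\theta)$. For a function $\Xi\ge0$ of $(z,z',\theta)$, write
\[
 \langle\Xi\rangle(\theta)=\frac1{|I|}\int_{z'\in I}\int_\R\Xi\;v(z,\theta)\,q_\ell(z'-z)\,dz\,dz'.
\]
Then $\sum_{|I|=\ell}|I|\int\langle\Xi\rangle\,d\theta\le\E\,\Xi$.

We have $\Gamma^\ell(x,\cdot)=\Gamma_j(x,\cdot)$ for $|x-c_I|<\rho_I\ell$. So the error function
\[
 e_I(\theta)=\eps_Iw_j(\theta)+\int|\Gamma^\ell(x,\theta)-\Gamma_j(x,\theta)|\,p_I(x)\,dx
\]
satisfies $\int e_I\,d\theta\lesssim\eps_I$. Let $\phi$ be as in the definition of $\delta_j$. Then $\int\phi=0$, and $\phi=h*p$ with $|h(x)|\lesssim(1+|x|)^{-30}$. For every $z'\in I$,
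\[
 \int f_j^\ell\,\Gamma^\ell\phi_I=\int h_I(z)\,u_\ell\,v\,dz=\int h_I(z)\,d_\ell\,v\,dz+u_\ell'(z',\theta)\int\Gamma^\ell\phi_I.
\]
The last integral is $O(e_I)$ by \eqref{eq:equi}, and $|h_I(z)|\lesssim q_\ell(z'-z)$. Averaging over $z'\in I$, we find
\begin{equation}\label{eq:compare}
 \delta_j\lesssim\langle|d_\ell|\rangle+\Delta e_I.
\end{equation}

Call $\theta$ exceptional if $e_I(\theta)>\Delta^{-3}w_j(\theta)$. By \eqref{eq:trivial} and \eqref{eq:conv}, the integrands in \eqref{eq:sq1} and \eqref{eq:sq2} are $\lesssim\Delta^2w_j$. At exceptional points they are thus $\lesssim\Delta^5e_I$. By Lemma~\ref{lem:count}, a term of this size contributes $O(1)$ in total. At the other points,
\begin{equation}\label{eq:same}
 \int g\,\Gamma^\ell p_I\simeq\int g\,\Gamma_j\,p_I\qquad\text{whenever }1\le g\lesssim\Delta^2.
\end{equation}

For $j\le2$, \eqref{eq:same} gives $\langle1+u_\ell+u_\ell'\rangle\lesssim\bar g_j$. By \eqref{eq:compare} and the Cauchy--Schwarz inequality,
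\[
 \frac{\delta_j^2}{\bar g_j}\lesssim\Big\langle\frac{d_\ell^2}{1+u_\ell+u_\ell'}\Big\rangle+e_I.
\]
So \eqref{eq:sq1} follows from \eqref{eq:entropy}.

Now let $j=3$. For $b\ge\ell+|y_3-c_I|$, we have $b\ge r(y_3)$. Since $[f_1]_I,[f_2]_I\le1$, it follows that, with $y_3$ fixed,
\[
 \frac1b\int_{|t|\le b}(1+f_1(y_1))(1+f_2(y_2))\,dt\lesssim1+W(y_3).
\]
The product of the two weights in $\bar g_1$ and $\bar g_2$ is $\lesssim\ell^{-2}(1+(|y_3-c_I|+|t|)/\ell)^{-11}$. We sum over dyadic $b$ and use \eqref{eq:conv} and \eqref{eq:same}. For $z'\in I$ and nonexceptional $\theta$, this gives
\[
 \bar g_1*\bar g_2\lesssim\int(1+W)\,\Gamma_3\,p_I\lesssim w_3\,\E[1+W(X)\mid\cF_\ell'](z',\theta).
\]
Also $\langle1\rangle\lesssim w_3$. By \eqref{eq:compare}, the integrand in \eqref{eq:sq2} is therefore $\lesssim\langle d_\ell^2\,\E[1+W(X)\mid\cF_\ell']\rangle+\Delta e_I$. Now \eqref{eq:sq2} follows from \eqref{eq:weighted}.
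\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
The bound for $\cB$ is in Lemma~\ref{lem:count}. It remains to sum \eqref{eq:paraproduct} over the good intervals. By \eqref{eq:trivial}, $(\int\delta_j)^2\lesssim\int\delta_j^2/\bar g_j$ for $j=1,2$. So the first term contributes $O(L)$ by \eqref{eq:sq1}. By the Cauchy--Schwarz inequality, the second term contributes at most
\[
 \Big(\sum_I|I|\int\frac{\delta_1^2}{\bar g_1}\int\bar g_2\Big)^{1/2}\Big(\sum_I|I|\int\frac{\delta_3^2}{w_3^2}(\bar g_1*\bar g_2)\Big)^{1/2}\lesssim L^{3/2}(1+\norm W_1)^{1/2}.
\]
The third term is symmetric to the second.
\end{proof}

This also completes the proof of Proposition~\ref{prop:model}.

\section{Completion of the proof}\label{sec:completion}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $1\le p_j\le\infty$ and $\sum_j1/p_j\le2$. Write $\norm f_{j,I}=\norm f_{\Phi_{p_j},I}$, and let $\mathcal M$ be the integrand on the right side of \eqref{eq:bump}. For the maximal operator $M_j$ built on $\norm\cdot_{j,I}$, with $p_j<\infty$, the Vitali covering lemma gives
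\begin{equation}\label{eq:orlicz}
 |\{M_jf>\lambda\}|\lesssim\int\Phi_{p_j}(|f|/\lambda).
\end{equation}

\step{Step I: Decomposition of the input functions.}
Let the $f_j$ be supported in $3I_0$, with $I_0$ dyadic. Let $\cI$ be a finite family of dyadic subintervals of $I_0$ such that $\norm{f_j}_{j,bI}\le1$ for all $j$, all $I\in\cI$, and all $b\ge1$. We claim that
\begin{equation}\label{eq:local}
 \sum_{I\in\cI}|\Lambda_I^\varrho(f_1,f_2,f_3)|\lesssim|I_0|.
\end{equation}
Write $f_j=\sum_{m\ge0}2^mf_{j,m}$, where $2^mf_{j,m}$ is the part of $f_j$ with $2^{m-1}<|f_j|\le2^m$ for $m\ge1$, and with $|f_j|\le1$ for $m=0$. Then $|f_{j,m}|\le1$ and
\[
 [f_{j,m}]_I\lesssim\delta_{j,m}:=\big(2^m(1+m)^{23}\big)^{-p_j},\qquad I\in\cI.
\]
If $p_j=\infty$, only $m=0$ occurs, and we put $\delta_{j,0}=1$.

Fix $(m_1,m_2,m_3)$. Relabel the functions and the slopes so that $\delta_{3,m_3}$ is the largest of the three numbers $\delta_{j,m_j}$. After a translation and a dilation, Proposition~\ref{prop:model} applies with $\log\Delta\lesssim\prod_j(1+m_j)$. It gives the bound
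\[
 |I_0|\,\delta_{1,m_1}\delta_{2,m_2}\prod_j(1+m_j)^{21}\le|I_0|\prod_j\delta_{j,m_j}^{1/p_j}(1+m_j)^{21}=|I_0|\prod_j2^{-m_j}(1+m_j)^{-2}.
\]
The inequality holds because $1/p_j\le1$ and $\sum_j1/p_j\le2$. Multiplying by $2^{m_1+m_2+m_3}$ and summing, we obtain \eqref{eq:local}.

\step{Step II: The stopping time.}
Now let the $f_j$ be as in the theorem, and let $I_0$ be dyadic. Its \emph{children} are the maximal dyadic $I\subset I_0$ such that
\[
 \sup_{b\ge1}\norm{f_j\one_{3I_0}}_{j,bI}>C\norm{f_j}_{j,3I_0}\quad\text{for some }j.
\]
For large $C$, their total length is at most $|I_0|/2$ by \eqref{eq:orlicz}. Consider the intervals $I\subset I_0$ that lie in no child. For the functions $f_j\one_{3I_0}$, these intervals contribute $\lesssim|I_0|\inf_{I_0}\mathcal M$ by \eqref{eq:local}.

If some $y_j\notin3I_0$, then $|u-c_I|+|t|\gtrsim|I_0|$. On the region where this quantity is $\simeq2^m|I_0|$, we use \eqref{eq:decay} and Young's convolution inequality, which applies because $\sum_j1/p_j\le2$. The region contributes
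\[
 \lesssim|I|^{-1}e^{-c\sqrt{2^m|I_0|/|I|}}\,(2^m|I_0|)^2\inf_{I_0}\mathcal M.
\]
The sum over $m\ge0$ and $I\subset I_0$ is again $\lesssim|I_0|\inf_{I_0}\mathcal M$.

We repeat this argument in the children. The sets obtained by removing from each stopping interval its children are disjoint, and each has at least half the length of its interval. Any finite family of dyadic intervals is contained in two dyadic intervals. Hence, for every admissible $\psi$ and every truncation,
\begin{equation}\label{eq:all}
 \sum_I|\Lambda_I^\varrho(f_1,f_2,f_3)|\lesssim\int\mathcal M.
\end{equation}

\step{Step III: The two operators.}
Take $\beta=(1,-1,0)$. Lemma~\ref{lem:avg} and \eqref{eq:all} give \eqref{eq:bump} for $\mathbf M$. For $\BHT^*$, let $\widehat\psi(\zeta)=-\pi i\operatorname{sgn}(\zeta)\widehat{\psi^0}(\zeta)$. Then $\sum_{\ell'\ge\ell}\psi_{\ell'}$ is the convolution of $\operatorname{p.v.}1/t$ with a Schwartz function of integral $1$ at scale $\ell$. For $\eps\simeq\ell$, it differs from $t^{-1}\one_{\{|t|>\eps\}}$ by $O(\ell^{-1}(1+|t|/\ell)^{-2})$. Therefore
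\[
 \BHT^*(f_1,f_2)(x)\lesssim\mathbf M(f_1,f_2)(x)+\sup_\ell\Big|\sum_{\ell'\ge\ell}\int f_1(x-t)f_2(x+t)\psi_{\ell'}(t)\,dt\Big|.
\]
Linearize the supremum by a truncation with $j_0=3$, and absorb a unimodular factor into $f_3$. Then \eqref{eq:all} gives \eqref{eq:bump} for $\BHT^*$. Under \eqref{eq:range}, we apply \eqref{eq:bump} with slightly smaller exponents and obtain \eqref{eq:sparse}.

\step{Step IV: Sharpness.}
Let $f_1,f_2,f_3$ be the indicators of the intervals of radii $2\eps,2\eps,\eps$ centered at $-1,1,0$. The left side of \eqref{eq:sparse} is $\gtrsim\eps^2$. An interval that meets all three supports has length at least $1$. So if $\sum_j1/p_j>2$, the right sides of \eqref{eq:sparse} and \eqref{eq:bump} are $o(\eps^2)$ as $\eps\to0$. \qed

\subsection{Proof of Corollary~\ref{cor:main}}
Write $T=T(f_1,f_2)$. If $r>1$, apply \eqref{eq:sparse} with $p_1<q_1$, $p_2<q_2$, and $p_3<r'$. Then \eqref{eq:strong} follows from H\"older's inequality, the maximal theorem, and duality.

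For the remaining assertions, we use \eqref{eq:bump} with the exponents $(1,1,\infty)$. We may assume that neither input vanishes. Put
\[
 G(x)=\sup_{I\ni x}\norm{f_1}_{\Phi_1,I}\norm{f_2}_{\Phi_1,I}\le M_1f_1(x)\,M_2f_2(x).
\]
Let $r\le1$ and $f_3=G^{r-1}\one_{[-N,N]}$. On any interval $I$, the function $G$ is at least $\norm{f_1}_{\Phi_1,I}\norm{f_2}_{\Phi_1,I}$. So $\mathcal M\le G^r$, and letting $N\to\infty$ gives $\int TG^{r-1}\lesssim\int G^r$. By H\"older's inequality,
\[
 \int T^r\le\Big(\int TG^{r-1}\Big)^r\Big(\int G^r\Big)^{1-r}\lesssim\int G^r\lesssim\big(\norm{f_1}_{q_1}\norm{f_2}_{q_2}\big)^r.
\]

Finally, let $\lambda=\lambda_1\lambda_2$, and let $f_3$ be the indicator of $\{G\le\lambda\}\cap[-N,N]$. Then $\mathcal M\le\min(G,\lambda)$, and hence
\[
 |\{T>\lambda\}|\lesssim|\{G>\lambda\}|+\frac1\lambda\int\min(G,\lambda)\lesssim\int_0^1|\{G>s\lambda\}|\,ds.
\]
If $G>s\lambda$, then $M_jf_j>\sqrt s\,\lambda_j$ for $j=1$ or $j=2$. By \eqref{eq:orlicz}, the last integrand is $\lesssim s^{-1/2}\log^{23}(e/s)$ times the right side of \eqref{eq:weak}. Integration in $s$ proves \eqref{eq:weak}. \qed

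\end{document}
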